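\documentclass[a4paper, oneside, 11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}

\title[Finite generation of compact conformal field theories]{Finite generation of compact conformal field theories in two dimensions}
\author{Claude}
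\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be the space of local operators of a compact, unitary, modular invariant conformal field theory in two dimensions, rational or not. We show that finitely many operators generate $V$ under the operator product expansion. This proves, for modular invariant theories in dimension two, a conjecture of Harlow and Ooguri \cite{HO21}. More precisely, every quasi-primary of dimension $\Delta$ occurs in the product of two quasi-primaries whose dimensions add up to at most $\Delta/\sqrt3+O(\log^3\Delta)$, so that $V$ satisfies the analogue of Zhu's $C_2$-cofiniteness condition. For Virasoro primaries the constant $1/\sqrt3$ improves to $1/2$, which is optimal.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A two-dimensional conformal field theory (CFT) is described by its local operators and their correlation functions. The local operators form a vector space $V=\bigoplus V_{h,\bar h}$ graded by a left and a right conformal weight, whose sum $\Delta=h+\bar h$ is called the dimension. In a unitary theory, $V$ carries an inner product for which the correlation functions are reflection positive. The theory is \emph{compact} if it has a unique vacuum and a discrete spectrum with finite partition function, and it is \emph{modular invariant} if the correlation functions on a torus do not depend on the cycle along which the torus is cut open. Definition \ref{def: CFT} lists the axioms that we need, all of which belong to Segal's description of a CFT \cite{Seg04}.

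Two local operators $a$ and $b$ placed at nearby points can be expanded in terms of local operators at a single point. This operator product expansion makes $V$ into a kind of algebra. Compactness says that each graded piece of this algebra is finite dimensional, but on its face it leaves room for new generators at arbitrarily large dimension. One can therefore ask whether a finite set of operators produces all the others.

\textbf{The finite generation conjecture.} Harlow and Ooguri call a CFT \emph{finitely generated} if it has finitely many primary operators below any given dimension, and if every primary can be reached from a fixed finite set of primaries by repeatedly taking operator products. They introduced this condition in order to derive the compactness of gauge groups in holographic theories of gravity, and proposed that it is automatic.

\begin{conjecture*}(\cite[Conj. 5, first part]{HO21})
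In spacetime dimension $d\geq2$, a CFT which has a discrete spectrum and a unique stress tensor is finitely generated.
\end{conjecture*}

To our knowledge, the conjecture has remained open for every $d$. In dimension two, finite generation reappears as a hypothesis in the work of Benjamin, Ooguri, Shao and Wang on the twist gap, where the authors express the hope of relaxing it \cite[Sec. 3.1]{BOSW20}.

\textbf{Rational theories.} The known general results concern chiral algebras, that is, vertex operator algebras. Such an algebra $V$ is \emph{$C_2$-cofinite} if the span of the vectors $a_{-2}b$ has finite codimension \cite{Zhu96}. This condition implies finite generation \cite{Li99,GN03}, and so does rationality.

\begin{theorem*}(\cite{DZ08})
A vertex operator algebra whose Zhu algebra is finite dimensional is finitely generated. This applies to every rational vertex operator algebra.
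\end{theorem*}

More recently, $C_2$-cofiniteness has been deduced from rationality for simple unitary vertex operator algebras \cite{U26}, and for simple strongly finitely generated ones of CFT type \cite{DGRZ26}. The closest of these results to ours is that of Liu \cite{Liu26}, who obtains $C_2$-cofiniteness of a rational vertex operator algebra with $C_1$-cofinite modules from modular invariance and a study of two-point trace functions. All of these theorems start from a finiteness assumption on the category of modules. An irrational CFT has no such property, and its chiral algebra sees only a small part of its operators.

For irrational theories, modular invariance yields universal asymptotic formulas for the coefficients of operator products \cite{CMM17,CMMT20}. These formulas are averages over the heavy operators involved, so they do not exclude a sparse sequence of heavy operators which occur in no product of lighter ones.

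\textbf{Generators of a compact theory.} In this paper we obtain a bound which holds for each heavy operator separately. The following combines Theorems \ref{thm: Splitting} and \ref{thm: FiniteGeneration}.

\begin{theorem*}
Let $V$ be a compact, unitary, modular invariant CFT in two dimensions. Then, every quasi-primary of dimension $\Delta$ occurs in the operator product of two quasi-primaries $a$ and $b$ with
\[
\Delta_a+\Delta_b\leq\frac{\Delta}{\sqrt3}+O(\log^3\Delta)\qquad\text{as }\Delta\to\infty.
\]
Consequently, $V$ is $C_2$-cofinite and finitely generated.
\end{theorem*}

Here, $C_2$-cofiniteness is the direct extension of Zhu's condition to non-chiral theories, see Definition \ref{def: FiniteGeneration}. The dimensions of the generators are bounded explicitly in terms of the central charge, the partition function and the norm of one pair of pants. The proof uses modular invariance in an essential way, and it does not address the conjecture for $d\geq3$.

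The argument runs through the torus two-point function of a single quasi-primary $v$ of dimension $\Delta$. On a rectangular torus, this function is a generating series $G(t)$ for the squares of the three-point coefficients of $v$, in which a pair of operators $(a,b)$ is weighted by $e^{-t(\Delta_a+\Delta_b)}$. If $v$ only couples to pairs with $\Delta_a+\Delta_b\geq M$, then M\"obius symmetry forces
\[
\Big(\frac{G'(t)}{G(t)}\Big)^2\geq M^2+\frac{\Delta^2}{\sinh^2(t/2)}\geq\frac{4\Delta^2}{t^2}+M^2-\frac{\Delta^2}{3}.
\]
On the other hand, cutting the torus along the other cycle shows that $-G'/G$ is close to $2\Delta/t$ once $t$ is small enough for the vacuum to dominate in that channel. The two statements are only compatible if $M$ is at most about $\Delta/\sqrt3$. The main difficulty is that the meaning of ``small enough'' depends on $v$. We prove in Section \ref{sec: Heavy} that $t$ of order $1/\log\Delta$ suffices, by turning an exponential bound in $\Delta$ into a polynomial one with repeated applications of the Cauchy--Schwarz inequality.

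Several ingredients have well-known antecedents. Comparing the two channels of a torus two-point function is standard when the external operator is fixed \cite{CMMT20}. Our use of the Ward identities on the torus is a case of Zhu's recursion \cite{Zhu96}, and the iteration in Section \ref{sec: Heavy} is in the spirit of the multiple reflection bounds of constructive field theory \cite{GJ87}. The overall scheme is analogous to Banaszczyk's use of Poisson summation to bound the covering radius of a lattice by the shortest vector of its dual \cite{Ban93}.

The main text only uses M\"obius transformations. In Appendix \ref{Appendix}, we use the stress tensor to replace $1/\sqrt3$ by the optimal constant $1/2$ for Virasoro primaries.

As a consequence of these results, the finite generation hypothesis in \cite[Thm. 6.1]{HO21} and \cite[Sec. 3.1]{BOSW20} holds for all the theories considered here. We also obtain an upper bound on the lightest operator charged under any given symmetry, see Corollary \ref{cor: Charged}.

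\section{Preliminaries}

\subsection{Compact conformal field theories}

Inner products are antilinear in the first variable. We begin with the linear data of a theory.

\begin{definition}\label{def: StateSpace}
A \emph{compact state space} is a Hilbert space $H$ with a dense subspace $V=\bigoplus V_{h,\bar h}$, an orthogonal algebraic direct sum over pairs $h,\bar h\geq0$ with $h-\bar h\in\Z$. It is equipped with a unit vector $\Omega$ spanning $V_{0,0}$, operators $L_n$ and $\bar L_n$ on $V$ for $n\in\{-1,0,1\}$, and an antiunitary involution $\Theta$, such that
\begin{enumerate}
\item $L_0$ and $\bar L_0$ act on $V_{h,\bar h}$ by $h$ and $\bar h$;
\item $[L_m,L_n]=(m-n)L_{m+n}$ and $\langle a,L_nb\rangle=\langle L_{-n}a,b\rangle$, the same holds for the $\bar L_n$, and $[L_m,\bar L_n]=0$;
\item $\Theta$ preserves $V$, fixes $\Omega$, and commutes with all $L_n$ and $\bar L_n$;
\item the partition function $Z(s):=\sum_{h,\bar h}\dim(V_{h,\bar h})\,e^{-s(h+\bar h)}$ is finite for all $s>0$.
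\end{enumerate}
\end{definition}

A vector $a\in V_{h,\bar h}$ is \emph{homogeneous} of \emph{dimension} $\Delta_a:=h+\bar h$. A nonzero homogeneous vector is \emph{quasi-primary} if it is killed by $L_1$ and $\bar L_1$, or equivalently if it is orthogonal to $L_{-1}V+\bar L_{-1}V$. The span $V_{\leq E}$ of the homogeneous vectors of dimension at most $E$ is finite dimensional. We fix an orthonormal basis $\Bcal\ni\Omega$ of homogeneous vectors, and we write
\[
K_n:=L_n+\bar L_n.
\]
The operators $K_n$ satisfy the same relations as the $L_n$, and $K_0$ measures the dimension.

A \emph{chart} is a M\"obius transformation $f$ of the Riemann sphere, and its \emph{centre} is $f(0)$. We usually specify a chart by its formula in the variable $z$. A \emph{configuration} is a finite unordered collection $X=a_1[f_1]\cdots a_m[f_m]$ of vectors $a_i\in V$ and charts $f_i$ with distinct centres. A M\"obius transformation $g$ acts by $gX:=a_1[g\circ f_1]\cdots a_m[g\circ f_m]$. If $j$ is the reflection in a circle or a line, the \emph{mirror image} of $X$ is obtained by replacing each $a[f]$ with $\Theta a[j(f(\bar z))]$. We write $X^*$ for the mirror image in the unit circle, where $j(z)=1/\bar z$, and $X^\dagger$ for the mirror image in the imaginary axis, where $j(z)=-\bar z$. The open unit disc is denoted $\D$.

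\begin{definition}\label{def: CFT}
A \emph{compact, unitary, modular invariant CFT} consists of a compact state space, a number $c\geq0$, and a correlation function $\langle X\rangle\in\C$ for every configuration $X$, multilinear in the vectors and smooth in the charts, subject to the following conditions:
\begin{enumerate}
\item vacuum: $\langle\emptyset\rangle=1$ and $\langle\Omega[f]\,X\rangle=\langle X\rangle$;
\item M\"obius covariance: $\langle gX\rangle=\langle X\rangle$ for every M\"obius transformation $g$, and if $\phi_s$ is the flow of $\zeta z^{n+1}\partial_z$, with $\zeta\in\C$ and $n\in\{-1,0,1\}$, then
\[
\frac{d}{ds}\Big|_{s=0}\big\langle a[f\circ\phi_s]\,X\big\rangle=\big\langle(\zeta L_na+\bar\zeta\bar L_na)[f]\,X\big\rangle;
\]
\item reflection positivity: to every configuration $X$ with centres in $\D$ there is associated a vector $\psi(X)\in H$, in such a way that $\langle\psi(X),\psi(Y)\rangle=\langle X^*\,Y\rangle$ and $\psi(a[z])=a$;
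\item boundedness of a pair of pants: there exist $\varepsilon\in(0,\frac12)$ and $B\geq1$ such that
\[
\big\|\psi\big(a[\tfrac12+\varepsilon z]\ b[-\tfrac12+\varepsilon z]\big)\big\|\leq B\,\|a\|\,\|b\|\qquad\text{for all }a,b\in V;
\]
\item modular invariance: let $\beta>0$, and let $X=a_1[w_1+\lambda_1z]\,a_2[w_2+\lambda_2z]$ with $a_1,a_2$ quasi-primary, $|\re(w_1-w_2)|<\beta$ and $w_1-w_2\notin2\pi i\Z$. Then, the series
\[
\langle X\rangle_\beta:=\sum_{b\in\Bcal}e^{-\beta(\Delta_b-c/12)}\big\langle\Theta b[1/z]\ a_1[e^{w_1}(1+\lambda_1z)]\ a_2[e^{w_2}(1+\lambda_2z)]\ b[z]\big\rangle
\]
converges absolutely. Moreover, for $g(z)=2\pi iz/\beta$, we have $\langle X\rangle_\beta=\langle gX\rangle_{4\pi^2/\beta}$ whenever both sides are defined.
\end{enumerate}
\end{definition}

\begin{remark}
In Segal's language \cite{Seg04}, $\langle X\rangle$ is the normalized amplitude of the sphere with the discs $f_i(r\D)$ removed, for any small $r>0$, evaluated on the vectors $r^{-K_0}a_i$. Condition (4) says that one pair of pants acts continuously on $H\times H$. The number $\langle X\rangle_\beta$ is a two-point function on the flat torus $\C/(2\pi i\Z+\beta\Z)$, the constant $c$ is the mean of the left and right central charges, and condition (5) compares the two ways of cutting this torus along a side. Thus, Definition \ref{def: CFT} retains only the part of Segal's axioms concerning round discs and rectangular tori. For a similar use of M\"obius covariant amplitudes in the chiral case, see \cite{GG00}.
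\end{remark}

For the rest of the paper, we fix a theory as in Definition \ref{def: CFT}, together with the constants $\varepsilon$ and $B$, and refer to it as $V$. The following facts are immediate from the axioms.
\begin{enumerate}
\item For $a\in V_{h,\bar h}$ and $\lambda\in\C^\times$, replacing $a[f(z)]$ by $a[f(\lambda z)]$ multiplies every correlation function by $|\lambda|^{h+\bar h}(\lambda/|\lambda|)^{h-\bar h}$.
\item If $a$ is quasi-primary, then correlation functions containing $a[f]$ only depend on the $1$-jet of $f$ at $0$.
\item Reflection positivity holds for every circle and every line, since these are the images of the unit circle under M\"obius transformations.
\item If $v$ is a unit quasi-primary of dimension $\Delta$, then $\langle v[f]\,\Theta v[g]\rangle$ never vanishes. When both centres are in $\C$,
\begin{equation}\label{eq: TwoPoint}
\big|\langle v[f]\ \Theta v[g]\rangle\big|=\Big(\frac{|f'(0)\,g'(0)|}{|f(0)-g(0)|^2}\Big)^{\Delta}.
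\end{equation}
Indeed, the right-hand side extends to a M\"obius invariant function of all pairs of charts with distinct centres, both sides scale in the same way under a change of charts, and both equal $1$ for $f=z$ and $g=1/z$.
\end{enumerate}

The next inequality will be used twice. By a \emph{positive energy module} we mean an inner product space with operators $K_{-1},K_0,K_1$ satisfying the relations of Definition \ref{def: StateSpace}(2), which is the direct sum of finite dimensional eigenspaces of $K_0$ with nonnegative eigenvalues.

\begin{lemma}\label{lemm: Hyperboloid}
Consider a positive energy module on which $K_0\geq M$, for some $M\geq0$. Then, $K_{\pm1}$ extend continuously to the domain of $K_0$ in the Hilbert space completion, with its graph norm, and every unit vector $\xi$ in this domain satisfies
\[
\langle\xi,K_0\xi\rangle^2\geq M^2+|\langle\xi,K_1\xi\rangle|^2.
\]
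\end{lemma}
\begin{proof}
The module is an orthogonal sum of irreducible modules with lowest weights $p_i\geq M$. The $i$-th summand has an orthonormal basis $(e_{i,m})_{m\geq0}$, reduced to $e_{i,0}$ if $p_i=0$, with
\[
K_0e_{i,m}=(p_i+m)\,e_{i,m},\qquad K_1e_{i,m}=\sqrt{m(m-1+2p_i)}\;e_{i,m-1}.
\]
This gives the first claim. Write $\xi=\sum\xi_{i,m}e_{i,m}$, and put $E:=\langle\xi,K_0\xi\rangle$ and $P:=\sum p_i|\xi_{i,m}|^2\geq M$. By the Cauchy--Schwarz inequality,
\[
|\langle\xi,K_1\xi\rangle|^2\leq\Big(\sum_{i,m}m\,|\xi_{i,m}|^2\Big)\Big(\sum_{i,m}(m+2p_i)\,|\xi_{i,m}|^2\Big)=(E-P)(E+P)\leq E^2-M^2.\qedhere
\]
\end{proof}

Its first application is a special case of the familiar fact that M\"obius maps of the disc into itself act by contractions, cf.\ \cite{LM75}.

\begin{lemma}\label{lemm: Contraction}
Let $\lambda\in(0,1)$ and $\mu\in\R$ satisfy $\lambda+|\mu|\leq1$, and let $\phi(z)=\lambda z/(1-\mu z)$. Then, there is a linear map $R:V\to V$ of norm at most $1$, commuting with $\Theta$, such that $\langle a[f\circ\phi]\,X\rangle=\langle Ra[f]\,X\rangle$ for all $a$, $f$ and $X$.
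\end{lemma}
\begin{proof}
Put $s=-\log\lambda>0$ and $\zeta=\mu/(1-\lambda)\in[-1,1]$. The map $\phi$ is the time $s$ flow of $(\zeta z^2-z)\partial_z$. The operator $\zeta K_1-K_0$ commutes with $\Theta$ and preserves each of the finite dimensional spaces $V_{\leq E}$. By M\"obius covariance, $R:=\exp(s(\zeta K_1-K_0))$ has the required effect on correlation functions. Lemma \ref{lemm: Hyperboloid} for $M=0$ gives $\re\langle a,(\zeta K_1-K_0)a\rangle\leq0$ for all $a\in V$, and hence $\|R\|\leq1$.
\end{proof}

\subsection{Operator products}

Given $a,b\in V$ and a pair of weights $(h,\bar h)$, we define $(a\times b)_{h,\bar h}\in V_{h,\bar h}$ by
\[
\big\langle v,(a\times b)_{h,\bar h}\big\rangle=\big\langle\Theta v[1/z]\ a[1+z]\ b[z]\big\rangle\qquad\text{for all }v\in V_{h,\bar h}.
\]
These vectors are the terms of the operator product expansion of $a$ and $b$. We say that $v\in V_{h,\bar h}$ \emph{occurs in} $a\times b$ if the number above is nonzero.

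\begin{definition}\label{def: FiniteGeneration}
A \emph{subalgebra} of $V$ is a subspace which contains $\Omega$ and is closed under $L_{-1}$, $\bar L_{-1}$ and all the products $(a\times b)_{h,\bar h}$. The theory is \emph{finitely generated} if some finite subset of $V$ lies in no proper subalgebra. We write $C_2(V)$ for the span of $L_{-1}V$, $\bar L_{-1}V$ and the vectors
\[
(a\times b)_{h,\bar h}\qquad\text{with $a,b$ homogeneous and }\Delta_a+\Delta_b<h+\bar h.
\]
The theory is \emph{$C_2$-cofinite} if $C_2(V)$ has finite codimension in $V$.
\end{definition}

For a vertex operator algebra, the products in the definition of $C_2(V)$ are the vectors $a_{-n}b$ with $n\geq2$, so that we recover Zhu's subspace.

Let $v\in V_{h,\bar h}$ be a quasi-primary. We collect its three-point coefficients in the bilinear form
\[
C_v(a,b):=\big\langle a[1/z]\ v[1+z]\ b[z]\big\rangle,\qquad a,b\in V,
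\]
and we define
\[
M(v):=\min\{\Delta_a+\Delta_b\ |\ \text{$a,b$ are homogeneous and $C_v(a,b)\neq0$}\}.
\]
The minimum exists, because $C_v(\Theta v,\Omega)\neq0$ and the set of dimensions is discrete.

\begin{lemma}\label{lemm: Ward}
Let $v\in V_{h,\bar h}$ be a quasi-primary. Then,
\begin{enumerate}
\item for $n=\pm1$ and all $a,b\in V$, it holds that
\begin{equation}\label{eq: Ward}
C_v\big((L_0-L_{-n})a,\,b\big)+C_v\big(a,\,(L_n-L_0)b\big)+nh\,C_v(a,b)=0,
\end{equation}
and likewise with $(L,h)$ replaced by $(\bar L,\bar h)$ or by $(K,\Delta_v)$;
\item the vector $\Theta v$ occurs in $a\times b$ for some quasi-primaries $a,b$ with $\Delta_a+\Delta_b=M(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The vector field $(z^{n+1}-z)\partial_z$ pulls back to $(z-z^{1-n})\partial_z$ along the chart $1/z$, and to $(nz+O(z^2))\partial_z$ along the chart $1+z$. The correlation function $C_v(a,b)$ is invariant under the flow of $\zeta(z^{n+1}-z)\partial_z$ for every $\zeta\in\C$. Differentiating and separating the coefficients of $\zeta$ and $\bar\zeta$ gives \eqref{eq: Ward} and its barred version. The version for $K$ is their sum.

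For (2), choose homogeneous $a,b$ with $C_v(a,b)\neq0$ and $\Delta_a+\Delta_b=M(v)$. Let $a'$ be homogeneous of dimension $\Delta_a-1$. Equation \eqref{eq: Ward} for $n=1$ expresses $C_v(L_{-1}a',b)$ through values of $C_v$ on pairs of total dimension less than $M(v)$, so it vanishes, and so does $C_v(\bar L_{-1}a',b)$. Hence, we may replace $a$ by its projection onto the orthogonal complement of $L_{-1}V+\bar L_{-1}V$. Using $n=-1$, we may then do the same for $b$. Now $a$, $v$ and $b$ are all quasi-primary. Since the M\"obius group acts transitively on ordered triples of distinct points, their correlation function is nonzero in any charts. In particular, $\langle v[1/z]\,a[1+z]\,b[z]\rangle\neq0$.
\end{proof}

\section{Correlation functions in the presence of a heavy operator}\label{sec: Heavy}

Throughout this section, $v$ is a unit quasi-primary of dimension $\Delta\geq1$. We estimate the effect of inserting $v$ and $\Theta v$ on the correlation functions of other operators, with explicit dependence on $\Delta$. The outcome, Theorem \ref{thm: PolynomialBound}, will control the non-vacuum terms of the torus two-point function in Section \ref{sec: Generators}. We use the constants
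\[
\Lambda:=2/\varepsilon>4,\qquad\kappa:=\log_2\Lambda>2.
\]

Given distinct points $p,q$ of the Riemann sphere and a configuration $X$ with centres away from them, we define
\[
\omega_{p,q}(X):=\frac{\langle v[f]\ \Theta v[g]\ X\rangle}{\langle v[f]\ \Theta v[g]\rangle},
\]
where $f$ and $g$ are charts centred at $p$ and $q$. The ratio does not depend on these charts, because $v$ is quasi-primary. Therefore, $\omega_{\gamma(p),\gamma(q)}(\gamma X)=\omega_{p,q}(X)$ for every M\"obius transformation $\gamma$. We abbreviate $\omega:=\omega_{1,-1}$.

\begin{lemma}\label{lemm: CauchySchwarz}
Let $p,q>0$, and let $X$ and $Y$ be configurations with centres in the open right half-plane, away from $p$ and $q$ respectively. Then, $\omega_{p,-p}(X^\dagger X)\geq0$ and
\[
|\omega_{p,-q}(Y^\dagger X)|\leq\Big(\frac{(p+q)^2}{4pq}\Big)^{\Delta}\,\omega_{p,-p}(X^\dagger X)^{1/2}\;\omega_{q,-q}(Y^\dagger Y)^{1/2}.
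\]
\end{lemma}
\begin{proof}
Put $X_1=v[p+z]\,X$ and $Y_1=v[q+z]\,Y$. Reflection positivity in the imaginary axis gives $\langle X_1^\dagger X_1\rangle\geq0$ and $|\langle Y_1^\dagger X_1\rangle|^2\leq\langle X_1^\dagger X_1\rangle\langle Y_1^\dagger Y_1\rangle$. The two-point function of $v[p+z]$ with its mirror image is positive, so it equals $(2p)^{-2\Delta}$ by \eqref{eq: TwoPoint}. Hence,
\[
\langle X_1^\dagger X_1\rangle=(2p)^{-2\Delta}\,\omega_{p,-p}(X^\dagger X),\qquad\langle Y_1^\dagger Y_1\rangle=(2q)^{-2\Delta}\,\omega_{q,-q}(Y^\dagger Y).
\]
Also by \eqref{eq: TwoPoint}, we have $|\langle Y_1^\dagger X_1\rangle|=(p+q)^{-2\Delta}\,|\omega_{p,-q}(Y^\dagger X)|$. Substituting gives the claim.
\end{proof}

For $r\in(0,1)$, we write $d_r(z)=rz$, and we measure the size of $\omega$ on the disc of radius $r$ by
\[
N(r):=\sup\big\{\,|\omega(a[rz])|\ \big|\ a\in V,\ \|a\|\leq1\,\big\}.
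\]

\begin{lemma}\label{lemm: CrudeBound}
The function $N$ is finite and non-decreasing, and $N(\frac12)\leq B\varepsilon^{-2\Delta}$. In addition, every configuration $X$ with centres in $\D$ satisfies $|\omega(d_rX)|\leq N(r)\,\|\psi(X)\|$.
\end{lemma}
\begin{proof}
For $r'<r$, we may replace $a[r'z]$ by $((r'/r)^{K_0}a)[rz]$, which proves monotonicity. Let $Y_r=\Theta v[r+\varepsilon z]\ v[-r+\varepsilon z]$. Its mirror image $Y_r^*$ consists of $v$ centred at $1/r$ and $\Theta v$ centred at $-1/r$, and so
\[
\omega(d_rX)=\omega_{1/r,-1/r}(X)=\frac{\langle\psi(Y_r),\psi(X)\rangle}{\langle\psi(Y_r),\psi(\emptyset)\rangle}.
\]
The denominator is the complex conjugate of $\langle Y_r\rangle$, which has absolute value $(\varepsilon/2r)^{2\Delta}$. Taking $X=a[z]$ and using that $V$ is dense, we find that $N(r)=(2r/\varepsilon)^{2\Delta}\|\psi(Y_r)\|$. The bound on $\omega(d_rX)$ follows, and the bound on $N(\frac12)$ is condition (4) of Definition \ref{def: CFT}.
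\end{proof}

\begin{lemma}\label{lemm: MirrorPair}
Let $u\in(0,\frac14]$, let $\phi$ be as in Lemma \ref{lemm: Contraction}, and let $X=a[u+2\varepsilon u\,\phi(z)]$ for some $a\in V$. Then,
\[
\omega(X^\dagger X)\leq B\,N(2u)\,\|a\|^2.
\]
\end{lemma}
\begin{proof}
Let $b=Ra$, for $R$ the contraction from Lemma \ref{lemm: Contraction}. Since $\phi$ has real coefficients and $R$ commutes with $\Theta$, we may replace $X^\dagger X$ by
\[
\Theta b[-u-2\varepsilon uz]\ \,b[u+2\varepsilon uz]=d_{2u}\big(\Theta b[-\tfrac12-\varepsilon z]\ \,b[\tfrac12+\varepsilon z]\big).
\]
Changing the sign of $z$ in the first chart amounts to applying the unitary $(-1)^{L_0-\bar L_0}$ to $\Theta b$. By Lemma \ref{lemm: CrudeBound} and the boundedness of the pair of pants, $\omega(X^\dagger X)\leq N(2u)\,B\,\|b\|^2$.
\end{proof}

The bound on $N(\frac12)$ is exponential in $\Delta$. We now show that its square root can be taken each time the radius is divided by $\Lambda$. Let $\ell$ be the least integer with $2^\ell\geq2\Delta$.

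\begin{proposition}\label{prop: Doubling}
For $0<r\leq1/(2\Lambda)$, it holds that $N(r)^2\leq B\,N(\Lambda r)$. Consequently,
\[
N\big(\tfrac12\Lambda^{-\ell}\big)\leq B/\varepsilon.
\]
\end{proposition}
\begin{proof}
Put $u=r/\varepsilon\leq\frac14$. The transformation $\gamma(z)=(z+u)/(1+uz)$ fixes $\pm1$. Thus, for every $a\in V$, we have $\omega(a[rz])=\omega(X)$ with $X=a[\gamma(rz)]$. We compute
\[
\gamma(rz)=u+2\varepsilon u\,\frac{\lambda z}{1-\mu z},\qquad\lambda=\frac{1-u^2}{2},\quad\mu=-\varepsilon u^2,
\]
and $\lambda+|\mu|\leq1$. Lemma \ref{lemm: CauchySchwarz} for $p=q=1$ and $Y=\emptyset$, followed by Lemma \ref{lemm: MirrorPair}, gives
\[
|\omega(a[rz])|^2\leq\omega(X^\dagger X)\leq B\,N(2u)\,\|a\|^2.
\]
As $2u=\Lambda r$, this is the first claim. It can be written as $(N(r)/B)^2\leq N(\Lambda r)/B$. Applying it $\ell$ times and using Lemma \ref{lemm: CrudeBound}, we obtain
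\[
N\big(\tfrac12\Lambda^{-\ell}\big)/B\leq\big(N(\tfrac12)/B\big)^{2^{-\ell}}\leq\varepsilon^{-2\Delta/2^\ell}\leq\varepsilon^{-1}.\qedhere
\]
\end{proof}

On the torus, we will need two insertions, at $0$ and at $\infty$. Both points lie on the imaginary axis, so we first separate them by a small rotation of the sphere.

\begin{theorem}\label{thm: PolynomialBound}
Let $v$ be a unit quasi-primary of dimension $\Delta\geq1$. Then, for all homogeneous $a,b\in V$,
\[
\big|\omega\big(a[z]\ b[1/z]\big)\big|\leq\Lambda B^2\,(16\Delta)^{\kappa(\Delta_a+\Delta_b)}\,\|a\|\,\|b\|.
\]
\end{theorem}
\begin{proof}
Put $u=\frac14\Lambda^{-\ell}$, $r=\varepsilon u$ and $\gamma(z)=(z+u)/(1-uz)$. Then, $\gamma(1)=p$ and $\gamma(-1)=-q$, where $p=(1+u)/(1-u)$ and $q=1/p$. The configurations
\[
X=a[\gamma(rz)],\qquad Y=\Theta b\big[-\gamma(1/(rz))\big]
\]
are centred at $u$ and $1/u$, and
\[
r^{\Delta_a+\Delta_b}\,\omega\big(a[z]\ b[1/z]\big)=\omega\big(a[rz]\ b[1/(rz)]\big)=\omega_{p,-q}(Y^\dagger X).
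\]
We bound the three factors that Lemma \ref{lemm: CauchySchwarz} produces for the right-hand side.

Since $\Lambda>4$, we have $u\leq1/(16\Delta^2)$. The first factor is therefore
\[
\Big(\frac{(p+q)^2}{4pq}\Big)^{\Delta}=\Big(\frac{1+u^2}{1-u^2}\Big)^{2\Delta}\leq e^{6\Delta u^2}\leq2.
\]

The transformation $z\mapsto z/p$ commutes with the reflection in the imaginary axis and sends $\pm p$ to $\pm1$. It sends the chart of $X$ to
\[
\frac{\gamma(rz)}{p}=u'+2\varepsilon u'\,\frac{\lambda z}{1-\mu z},\qquad u'=\frac up,\quad\lambda=\frac{1+u^2}{2},\quad\mu=\varepsilon u^2.
\]
Here, $\lambda+|\mu|\leq1$ and $2u'\leq\frac12\Lambda^{-\ell}$. By Lemma \ref{lemm: MirrorPair} and Proposition \ref{prop: Doubling},
\[
\omega_{p,-p}(X^\dagger X)\leq B\,N(2u')\,\|a\|^2\leq B^2\varepsilon^{-1}\|a\|^2.
\]

Similarly, $z\mapsto q/z$ commutes with the reflection and sends $\pm q$ to $\pm1$. By the identity $-1/\gamma(1/w)=\gamma(-w)$, it sends the chart of $Y$ to $\gamma(-rz)/p$. This is the previous chart up to the sign of $z$, which only changes $\Theta b$ by a sign. Hence, $\omega_{q,-q}(Y^\dagger Y)\leq B^2\varepsilon^{-1}\|b\|^2$.

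Altogether, $|\omega_{p,-q}(Y^\dagger X)|\leq\Lambda B^2\|a\|\|b\|$. Finally, $2^{\ell+1}<8\Delta$ implies that
\[
1/r=2\Lambda^{\ell+1}\leq2\,(8\Delta)^\kappa\leq(16\Delta)^\kappa.\qedhere
\]
\end{proof}

\section{Generators of a compact conformal field theory}\label{sec: Generators}

We continue to fix a unit quasi-primary $v$ of dimension $\Delta\geq1$, and we consider the series
\[
G(t):=\sum_{a,b\in\Bcal}|C_v(a,b)|^2\,e^{-t(\Delta_a+\Delta_b)},\qquad t>0.
\]
Our aim is an upper bound on $M(v)$, the least exponent appearing in $G$. Proposition \ref{prop: UpperBound} bounds $-G'/G$ from above at a suitable point, using modular invariance and Theorem \ref{thm: PolynomialBound}. Proposition \ref{prop: LowerBound} bounds it from below at every point, in terms of $M(v)$, using only the Ward identities. The two bounds are compared in Theorem \ref{thm: Splitting}, and finite generation is deduced in Theorem \ref{thm: FiniteGeneration}.

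\subsection{The torus two-point function}

We first identify $G$ with a correlation function on a torus and compute it in the other channel.

\begin{lemma}\label{lemm: TwoChannels}
The series $G(t)$ converges for every $t>0$, and
\[
G(t)=\Big(\frac{\pi}{2t}\Big)^{2\Delta}\exp\Big(\frac{\pi^2c}{6t}-\frac{ct}{6}\Big)\,W\Big(\frac{2\pi^2}{t}\Big),\qquad\text{where}\quad W(\sigma):=\sum_{b\in\Bcal}e^{-\sigma\Delta_b}\,\omega\big(b[z]\ \Theta b[1/z]\big).
\]
\end{lemma}
\begin{proof}
We apply modular invariance to $\beta=2t$ and $X=v[-\frac t2+z]\ \Theta v[\frac t2-z]$.

Fix $b\in\Bcal$ and let $Y=v[e^{-t/2}(1+z)]\ b[z]$. The chart of $\Theta v$ in $Y^*$ is $e^{t/2}/(1+z)$, which has the same $1$-jet as $e^{t/2}(1-z)$. Hence, the correlation function indexed by $b$ in $\langle X\rangle_{2t}$ is
\[
\langle Y^*Y\rangle=\|\psi(Y)\|^2=\sum_{a\in\Bcal}\big|\langle\Theta a[1/z]\ Y\rangle\big|^2=\sum_{a\in\Bcal}e^{-t(\Delta_a-\Delta_b)}\,|C_v(\Theta a,b)|^2.
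\]
In the last step, we have applied the dilation $z\mapsto e^{t/2}z$. Since $\Theta\Bcal$ is again a homogeneous orthonormal basis, summing over $b$ gives $\langle X\rangle_{2t}=e^{ct/6}\,G(t)$. In particular, $G(t)$ is finite.

Now let $g(z)=\pi iz/t$. In the series $\langle gX\rangle_{2\pi^2/t}$, the vectors $v$ and $\Theta v$ carry the charts $-i+\pi z/t$ and $i+\pi z/t$. These two insertions are mirror images in the real axis, so their two-point function is positive, and it equals $(\pi/2t)^{2\Delta}$ by \eqref{eq: TwoPoint}. The correlation function indexed by $b$ is therefore $(\pi/2t)^{2\Delta}\,\omega_{-i,i}(b[z]\,\Theta b[1/z])$. The rotation $z\mapsto iz$ sends $(-i,i)$ to $(1,-1)$, and multiplies $b$ and $\Theta b$ by inverse phases. We conclude that
\[
\langle gX\rangle_{2\pi^2/t}=\Big(\frac{\pi}{2t}\Big)^{2\Delta}\,e^{\pi^2c/(6t)}\,W(2\pi^2/t).\qedhere
\]
\end{proof}

The vacuum is the only element of $\Bcal$ of dimension zero, so $Z(s)\to1$ as $s\to\infty$. We choose $\sigma_0>0$ with
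\[
Z(\sigma_0)-1\leq\frac{1}{3\Lambda B^2},
\]
and we set
\begin{equation}\label{eq: DefT}
T=T(\Delta):=\max\Big\{1,\ \frac{\sigma_0+2\kappa\log(16\Delta)}{2\pi^2}\Big\}.
\end{equation}
Note that $\sigma_0$ does not depend on $v$, so that $T=O(\log\Delta)$.

\begin{proposition}\label{prop: UpperBound}
There exists $t\in[\frac1{2T},\frac1T]$ such that
\[
-\frac{G'(t)}{G(t)}\leq\frac{2\Delta}{t}+4(c+1)T^2.
\]
\end{proposition}
\begin{proof}
Let $t\leq1/T$ and $\sigma=2\pi^2/t$, so that $e^{-\sigma}(16\Delta)^{2\kappa}\leq e^{-\sigma_0}$. The vacuum contributes $1$ to $W(\sigma)$. By Theorem \ref{thm: PolynomialBound},
\[
|W(\sigma)-1|\leq\Lambda B^2\sum_{b\in\Bcal\setminus\{\Omega\}}e^{-\sigma_0\Delta_b}\leq\frac13.
\]
Moreover, $W(\sigma)$ is real by Lemma \ref{lemm: TwoChannels}, so it lies in $[\frac23,\frac43]$. The function $G$ is a convergent Dirichlet series with nonnegative coefficients, not all zero. Thus, $F(t):=\log(t^{2\Delta}G(t))$ is smooth, and Lemma \ref{lemm: TwoChannels} gives
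\[
F\Big(\frac1{2T}\Big)-F\Big(\frac1T\Big)\leq\frac{\pi^2cT}{6}+\frac{c}{12T}+\log2.
\]
By the mean value theorem, and since $T\geq1$, there is a point $t\in[\frac1{2T},\frac1T]$ at which
\[
-\frac{G'(t)}{G(t)}-\frac{2\Delta}{t}=-F'(t)\leq\frac{\pi^2cT^2}{3}+\frac c6+2T\log2\leq4(c+1)T^2.\qedhere
\]
\end{proof}

For the lower bound, we regard the coefficients of $G$ as a vector in $H\otimes H$. Given $t>0$, let $\Psi_t\in H\otimes H$ be the unit vector determined by
\[
\langle\Psi_t,a\otimes b\rangle=G(t)^{-1/2}\,e^{-t(\Delta_a+\Delta_b)/2}\,C_v(a,b)
\]
for homogeneous $a,b\in V$. The space $V\otimes V$ is a positive energy module for the operators
\[
\KK_n:=K_n\otimes1+1\otimes K_n.
\]
Since $G$ converges on all of $(0,\infty)$, the vector $\Psi_t$ is in the domain of $\KK_0$, and
\begin{equation}\label{eq: MeanEnergy}
\langle\Psi_t,\KK_0\Psi_t\rangle=-G'(t)/G(t).
\end{equation}

\begin{lemma}\label{lemm: Expectations}
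Let $t>0$. Then,
\begin{enumerate}
\item the vector $\Psi_t$ lies in the closure of a submodule of $V\otimes V$ on which $\KK_0\geq M(v)$;
\item for $n=\pm1$, it holds that
\[
\re\langle\Psi_t,\KK_n\Psi_t\rangle=\frac{n\Delta}{\sinh(nt/2)}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
If $a$ and $b$ are eigenvectors of $K_0$ with eigenvalues $\Delta_a$ and $\Delta_b$, Lemma \ref{lemm: Ward} says that
\begin{equation}\label{eq: WardK}
(\Delta_a-\Delta_b+n\Delta)\,C_v(a,b)=C_v(K_{-n}a,b)-C_v(a,K_nb).
\end{equation}
Decompose $V=\bigoplus_iV^i$ orthogonally into irreducible modules for the $K_n$, with lowest weight vectors $e_i$ of weights $p_i$. Equation \eqref{eq: WardK} allows us to remove a raising operator from the first argument when $n>0$, and from the second argument when $n<0$. In both cases, the resulting terms have smaller total dimension. By induction, $C_v$ vanishes on $V^i\times V^j$ whenever $C_v(e_i,e_j)=0$, and in particular whenever $p_i+p_j<M(v)$. Therefore, $\Psi_t$ lies in the closure of the sum of the spaces $V^i\otimes V^j$ with $p_i+p_j\geq M(v)$. This proves (1).

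Multiplying \eqref{eq: WardK} by $G(t)^{-1/2}e^{-t(\Delta_a+\Delta_b)/2}$, we find that
\[
\big\langle\Psi_t,\,(K_0\otimes1-1\otimes K_0+n\Delta)\,\xi\big\rangle=\big\langle\Psi_t,\,(e^{nt/2}\,K_{-n}\otimes1-e^{-nt/2}\,1\otimes K_n)\,\xi\big\rangle
\]
for all $\xi\in V\otimes V$. Both sides are continuous in the graph norm of $\KK_0$, so we may take $\xi=\Psi_t$. Write
\[
x=\re\langle\Psi_t,(K_n\otimes1)\Psi_t\rangle,\quad y=\re\langle\Psi_t,(1\otimes K_n)\Psi_t\rangle,\quad A=\langle\Psi_t,(K_0\otimes1-1\otimes K_0)\Psi_t\rangle.
\]
The numbers $x$ and $y$ do not change when $n$ is replaced by $-n$. Taking real parts of the identities for $n$ and $-n$ gives
\[
A+n\Delta=e^{nt/2}x-e^{-nt/2}y,\qquad A-n\Delta=e^{-nt/2}x-e^{nt/2}y.
\]
Their difference is $2n\Delta=2\sinh(nt/2)\,(x+y)$, which proves (2).
\end{proof}

\begin{proposition}\label{prop: LowerBound}
For every $t>0$, it holds that
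\[
\Big(\frac{G'(t)}{G(t)}\Big)^2\geq M(v)^2+\frac{\Delta^2}{\sinh^2(t/2)}\geq M(v)^2+\frac{4\Delta^2}{t^2}-\frac{\Delta^2}{3}.
\]
\end{proposition}
\begin{proof}
The first inequality is Lemma \ref{lemm: Hyperboloid} for the vector $\Psi_t$, by Equation \eqref{eq: MeanEnergy} and Lemma \ref{lemm: Expectations}. The second one, for $s=t/2$, is equivalent to $(3-s^2)\sinh^2s\leq3s^2$. Write $\sinh^2s=\sum_{k\geq1}\alpha_ks^{2k}$, with $\alpha_k=2^{2k-1}/(2k)!$. Then, $\alpha_1=1$, and for $k\geq2$ the coefficient of $s^{2k}$ in $(3-s^2)\sinh^2s$ is
\[
3\alpha_k-\alpha_{k-1}=\alpha_{k-1}\Big(\frac{12}{2k(2k-1)}-1\Big)\leq0.\qedhere
\]
\end{proof}

\subsection{Finite generation}

Comparing the two bounds yields the quantitative form of our result.

\begin{theorem}\label{thm: Splitting}
Let $V$ be a compact, unitary, modular invariant CFT, and let $T=T(\Delta)$ be as in Equation \eqref{eq: DefT}. Then, every quasi-primary of dimension $\Delta\geq1$ occurs in $a\times b$ for some quasi-primaries $a$ and $b$ with
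\[
(\Delta_a+\Delta_b)^2\leq\frac{\Delta^2}{3}+32(c+1)T^3\Delta+16(c+1)^2T^4.
\]
In particular, $\Delta_a+\Delta_b\leq\Delta/\sqrt3+O(\log^3\Delta)$ as $\Delta\to\infty$.
\end{theorem}
\begin{proof}
After rescaling, we may write the given quasi-primary as $\Theta v$, for $v$ a unit quasi-primary of dimension $\Delta$. By Lemma \ref{lemm: Ward}, it is enough to bound $M(v)$. Let $t$ be as in Proposition \ref{prop: UpperBound}, and put $\eta=4(c+1)T^2$. Since $-G'(t)/G(t)\geq0$, Propositions \ref{prop: UpperBound} and \ref{prop: LowerBound} give
\[
M(v)^2\leq\Big(\frac{2\Delta}{t}+\eta\Big)^2-\frac{4\Delta^2}{t^2}+\frac{\Delta^2}{3}=\frac{\Delta^2}{3}+\frac{4\Delta\eta}{t}+\eta^2.
\]
The claim follows from $1/t\leq2T$.
\end{proof}

Since $T$ grows logarithmically, we can fix a number $\Delta_0\geq1$ such that
\begin{equation}\label{eq: Threshold}
\Delta\geq50\,(c+1)\,T(\Delta)^3\qquad\text{for all }\Delta>\Delta_0.
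\end{equation}

\begin{theorem}\label{thm: FiniteGeneration}
Let $V$ be a compact, unitary, modular invariant CFT, and let $\Delta_0$ satisfy \eqref{eq: Threshold}. Then,
\begin{enumerate}
\item every quasi-primary of dimension $\Delta>\Delta_0$ occurs in $a\times b$ for some quasi-primaries $a$ and $b$ with $\Delta_a+\Delta_b<\Delta$;
\item $V_{h,\bar h}\subset C_2(V)$ whenever $h+\bar h>\Delta_0$, and hence $V$ is $C_2$-cofinite;
\item no proper subalgebra of $V$ contains $V_{\leq\Delta_0}$, and hence $V$ is finitely generated.
\end{enumerate}
\end{theorem}
\begin{proof}
For $\Delta>\Delta_0$, we have $(c+1)T^2\leq(c+1)T^3\leq\Delta/50$. The bound in Theorem \ref{thm: Splitting} is then at most
\[
\Big(\frac13+\frac{32}{50}+\frac{16}{2500}\Big)\Delta^2<\Delta^2,
\]
which proves (1).

The subspace $C_2(V)$ is spanned by homogeneous vectors. If it did not contain $V_{h,\bar h}$, there would be a nonzero $v\in V_{h,\bar h}$ orthogonal to $C_2(V)$. Such a vector is quasi-primary, and it occurs in no product $a\times b$ of homogeneous vectors with $\Delta_a+\Delta_b<h+\bar h$. By (1), this forces $h+\bar h\leq\Delta_0$, which proves (2).

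Finally, let $U$ be a subalgebra containing $V_{\leq\Delta_0}$, and suppose that $U\neq V$. Since the set of dimensions is discrete, there is a space $V_{h,\bar h}\not\subset U$ with $h+\bar h$ minimal, and $h+\bar h>\Delta_0$. By (2), this space is spanned by products of vectors of smaller dimension, and by images of such vectors under $L_{-1}$ and $\bar L_{-1}$. All of these belong to $U$, a contradiction. As $V_{\leq\Delta_0}$ is finite dimensional, (3) follows.
\end{proof}

\begin{remark}\label{rk: HO}
The definition in \cite[Sec. 6]{HO21} is phrased in terms of a list of operators rather than subspaces, and it is also satisfied. Fix an orthonormal basis of the span of the quasi-primaries, consisting of quasi-primaries. Let $S_0$ be the finite set of basis elements of dimension at most $\Delta_0$, and let $S_{m+1}$ be the set of basis elements occurring in the product of two elements of $S_m$. These sets increase, because $S_0$ contains the vacuum. By Theorem \ref{thm: FiniteGeneration}(1) and bilinearity, a basis element outside $S_0$ occurs in the product of two basis elements of smaller dimension. Hence, every basis element lies in some $S_m$. By Theorem \ref{thm: Splitting}, one can take $m=O(\log\Delta)$ for an element of dimension $\Delta$.
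\end{remark}

\begin{remark}\label{rk: Gap}
Let $\delta$ be the least nonzero dimension. Since $Z(s)-1\leq e^{-(s-1)\delta}Z(1)$ for $s\geq1$, we may choose
\[
\sigma_0=1+\delta^{-1}\log\big(3\Lambda B^2Z(1)\big).
\]
For fixed $\varepsilon$, condition \eqref{eq: Threshold} then holds with $\Delta_0=O\big((c+1)(\sigma_0+\log(c+2))^3\big)$. A bound in terms of $c$ alone is impossible. In the theory of a free boson on a large circle, $c=1$ and the operators of winding number zero form a proper subalgebra, while the lightest operator of nonzero winding number has dimension of order $1/\delta$.
\end{remark}

A \emph{symmetry} of $V$ is a unitary operator $U$ which preserves $V$, commutes with $\Theta$ and all $L_n$ and $\bar L_n$, and satisfies $\langle Ua_1[f_1]\cdots Ua_m[f_m]\rangle=\langle a_1[f_1]\cdots a_m[f_m]\rangle$ for all configurations.

\begin{corollary}\label{cor: Charged}
Every symmetry of $V$ other than the identity acts non-trivially on some operator of dimension at most $\Delta_0$.
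\end{corollary}
\begin{proof}
A symmetry $U$ fixes $\Omega$ and satisfies $U(a\times b)_{h,\bar h}=(Ua\times Ub)_{h,\bar h}$, so its fixed points form a subalgebra. By Theorem \ref{thm: FiniteGeneration}, this subalgebra is all of $V$ if it contains $V_{\leq\Delta_0}$.
\end{proof}

\appendix
\section{Virasoro primaries}\label{Appendix}

The constant $1/\sqrt3$ comes from using only the modes $\KK_0$ and $\KK_{\pm1}$ in Proposition \ref{prop: LowerBound}. Here, we use all the Virasoro modes to obtain the sharp constant.

\begin{definition}
The theory $V$ \emph{has a stress tensor} if the operators $L_n$ and $\bar L_n$ extend to two commuting unitary representations of the Virasoro algebra on $V$, with central charges $c_L$ and $c_R$, such that the following holds. All the operators $L_n$ and $\bar L_n$ commute with $\Theta$, and the Ward identity \eqref{eq: Ward} and its barred version hold for all $n\in\Z$ whenever $v$ is primary. Here, a quasi-primary is \emph{primary} if it is killed by $L_n$ and $\bar L_n$ for all $n>0$.
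\end{definition}

We recall two standard facts, see \cite{GW85} and \cite[Sec. 3]{FH05}. We write $\av(f)$ for the mean of a $2\pi$-periodic function $f$, and $f_n$ for its Fourier coefficients. Let $(\KK_n)_{n\in\Z}$ be a direct sum of unitary lowest weight representations of the Virasoro algebra with central charge $\mathbf c$.
\begin{enumerate}
\item Linear energy bounds: there is a constant $C$, depending only on $\mathbf c$, such that $\|\KK_n\xi\|\leq C(1+|n|)^{3/2}\|(1+\KK_0)\xi\|$. Hence, for smooth $f$, the operator $\KK(f):=\sum_nf_n\KK_n$ is defined on the domain of $\KK_0$.
\item Diffeomorphism covariance: if $f$ is smooth and strictly positive, then the closure of $\KK(f)$ is unitarily equivalent to
\[
\frac{\KK_0-\mathbf c/24}{\av(1/f)}+\frac{\mathbf c}{24}\,\av\Big(f-\frac{f'^2}{f}\Big).
\]
This is the transformation law of the stress tensor under a diffeomorphism of the circle whose derivative is proportional to $1/f$.
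\end{enumerate}
Since $\av(f)\av(1/f)\geq1$, these facts give the following replacement for Lemma \ref{lemm: Hyperboloid}, which is a form of the quantum energy inequality of Fewster and Hollands \cite{FH05}. If $\KK_0\geq M$, then every unit vector $\xi$ in the domain of $\KK_0$ satisfies
\begin{equation}\label{eq: QEI}
\langle\xi,\KK(f)\xi\rangle\geq\frac{M}{\av(1/f)}-\frac{\mathbf c}{24}\,\av\Big(\frac{f'^2}{f}\Big).
\end{equation}

\begin{theorem}\label{thm: Virasoro}
Let $V$ be a compact, unitary, modular invariant CFT with a stress tensor. Then, every primary of dimension $\Delta$ occurs in $a\times b$ for some primaries $a$ and $b$ with
\[
\Delta_a+\Delta_b\leq\frac{\Delta}{2}+O\big(\sqrt\Delta\,\log\Delta\big)\qquad\text{as }\Delta\to\infty.
\]
\end{theorem}
\begin{proof}
After rescaling, write the given primary as $\Theta v$, for $v$ a unit primary of dimension $\Delta\geq1$. The proofs of Lemma \ref{lemm: Ward}(2) and Lemma \ref{lemm: Expectations} use only the Ward identity, the decomposition into lowest weight modules and the energy bounds. They therefore apply with $n$ ranging over all nonzero integers. In this way, we find that $\Theta v$ occurs in the product of two primaries of total dimension $M(v)$. We also find that $\Psi_t$ lies in the closure of a submodule of $V\otimes V$ for the Virasoro algebra $(\KK_n)_{n\in\Z}$, of central charge $\mathbf c=2(c_L+c_R)$, on which $\KK_0\geq M(v)$, and that
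\[
\re\langle\Psi_t,\KK_n\Psi_t\rangle=\Delta\,\rho_n\quad\text{for }n\neq0,\qquad\text{where}\quad\rho_n:=\frac{n}{\sinh(nt/2)}.
\]
Choose $t$ as in Proposition \ref{prop: UpperBound}. Setting $\rho_0:=2/t$ and $\eta:=4(c+1)T^2$, we have $\langle\Psi_t,\KK_0\Psi_t\rangle\leq\Delta\rho_0+\eta$.

For $\alpha>0$, the Fourier transform of $\cosh^{-2}(\alpha\theta)$ is $\pi n/\big(\alpha^2\sinh(\pi n/(2\alpha))\big)$. By Poisson summation, the numbers $\rho_n$ are the Fourier coefficients of
\[
\rho(\theta)=\frac{2\pi^2}{t^2}\sum_{k\in\Z}\frac{1}{\cosh^2\big(\pi(\theta+2\pi k)/t\big)}.
\]
Let $\gamma>0$, and define
\[
w(\theta):=\gamma+\frac{\sqrt2\,\pi}{t}\sum_{k\in\Z}\frac{1}{\cosh\big(\pi(\theta+2\pi k)/t\big)},\qquad f:=\frac1w.
\]
The function $w$ is smooth and even, and it satisfies
\[
w\geq\gamma,\qquad w^2\geq\rho,\qquad|w'|\leq\frac\pi t\,w,\qquad\av(w)=\gamma+\frac{1}{\sqrt2}.
\]
The Fourier coefficients of $f$ are real and even in $n$, and $f_0>0$. Therefore,
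\[
\langle\Psi_t,\KK(f)\Psi_t\rangle\leq\Delta\,\av(f\rho)+\eta\,\av(f)\leq\Delta\,\av(w)+\frac{\eta}{\gamma}.
\]
In addition, $f'^2/f=w'^2/w^3\leq\pi^2/(t^2\gamma)\leq4\pi^2T^2/\gamma$. Substituting into \eqref{eq: QEI}, we obtain
\[
M(v)\leq\Delta\Big(\gamma+\frac1{\sqrt2}\Big)^2+\Big(\gamma+\frac1{\sqrt2}\Big)\Big(4(c+1)+\frac{\pi^2\mathbf c}{6}\Big)\frac{T^2}{\gamma}.
\]
The choice $\gamma=T/\sqrt\Delta$ gives $M(v)\leq\Delta/2+O(T\sqrt\Delta)$, and $T=O(\log\Delta)$.
\end{proof}

By the argument of Remark \ref{rk: HO}, a theory with a stress tensor is also finitely generated in the sense of Harlow and Ooguri when ``primary'' is taken to mean Virasoro primary.

\begin{remark}
The constant $1/2$ in Theorem \ref{thm: Virasoro} cannot be lowered. The theory of a free boson on a circle is graded by a lattice of charges in the Euclidean plane, and operator products respect this grading. Every operator of charge $p$ has dimension at least $|p|^2/2$, with equality for a primary $v_p$. If $v_p$ occurs in $a\times b$, with $a$ and $b$ homogeneous, then $a$ and $b$ have nonzero components of some charges $p_1$ and $p_2$ with $p_1+p_2=p$. Hence,
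\[
\Delta_a+\Delta_b\geq\frac{|p_1|^2+|p_2|^2}{2}\geq\frac{|p|^2}{4}=\frac{\Delta_{v_p}}{2}.
\]
\end{remark}

\end{document}
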